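\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\Hess}{Hess}

\begin{document}

\title[Fermi surfaces of photonic crystals]{Fermi surfaces of generic photonic crystals are irreducible at every non-zero frequency}
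\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\varepsilon$ and $\mu$ be smooth positive periodic functions on $\bR^3$. Let $F_\omega$ be the complex Fermi surface of the associated Maxwell system at a frequency $\omega\neq 0$. We prove that $F_\omega$ has at most two irreducible components modulo the dual lattice, and that under an explicit generic condition it has only one, for every $\omega$. For a non-magnetic medium, the condition is that the refractive index is not a finite sum of functions of one linear variable.

It follows, by the method of Kuchment-Vainberg, that a smooth localized defect in such a crystal creates no eigenvalue in the interior of a spectral band.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma$ be a lattice in $\bR^3$ and put $\bT=\bR^3/\Gamma$. Let $\Lambda$ be the dual lattice, consisting of the vectors $m$ with $m\cdot\Gamma\subseteq 2\pi\bZ$. Let $\varepsilon$ and $\mu$ be smooth positive functions on $\bT$. They describe an isotropic photonic crystal with refractive index $n=\sqrt{\varepsilon\mu}$, whose Fourier coefficients we denote by $\hat n(m)$. For $\omega\in\bC^\times$, consider the Maxwell system
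\begin{equation}\label{Max}
\nabla\times E=i\omega\mu H,\qquad \nabla\times H=-i\omega\varepsilon E.
\end{equation}
Its Fermi surface $F_\omega$ is the set of $k\in\bC^3$ for which (\ref{Max}) has a non-zero solution equal to $e^{ik\cdot x}$ times a $\Gamma$-periodic field. This is a $\Lambda$-periodic analytic hypersurface.

For periodic Schr\"odinger operators, Fermi varieties are expected to be irreducible modulo $\Lambda$, apart from exceptional energies (see \cite{Kuc16}). Kn\"orrer-Trubowitz \cite{KT} proved the analogous statement for the Bloch variety in the plane, B\"attig-Kn\"orrer-Trubowitz \cite{BKT} treated separable potentials in dimension three, and the case of difference operators was settled in \cite{GKT,Liu}. The question matters because of a theorem of Kuchment-Vainberg \cite{KV}: irreducibility prevents a localized perturbation from creating eigenvalues inside the spectral bands. When the Fermi variety is reducible, such eigenvalues can occur \cite{Shi}.

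For the Maxwell system, Morame \cite{Mor} proved that the periodic operator has absolutely continuous spectrum. To our knowledge, it has remained open whether $F_\omega/\Lambda$ is irreducible and whether a localized defect can trap light at a frequency inside a band (see \cite{Kuc01} for background on defect modes). A new difficulty here is polarization. The Fermi surface of the vacuum consists of double quadrics, and in a layered medium the two polarizations do give two components (Remark \ref{layered}). Thus one has to decide when the medium joins them. We show that it does so under the following conditions.
\begin{itemize}
\item[(A)] $\int_\bT|\nabla\log\varepsilon|^2\neq\int_\bT|\nabla\log\mu|^2$.
\item[(B)] The set $\{m\in\Lambda\mid \hat n(m)\neq0\}$ is not contained in finitely many lines through the origin.
\end{itemize}

\begin{thm}\label{main}
Let $\omega\in\bC^\times$. Then $F_\omega/\Lambda$ has at most two irreducible components. If \textup{(A)} and \textup{(B)} hold, then it is irreducible.
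\end{thm}

The conditions do not involve $\omega$, and they hold on a dense $G_\delta$ set of media. If $\mu$ is constant, then (B) implies (A). Condition (B) holds whenever $n$ is a constant plus the $\Gamma$-translates of a non-zero $\varphi\in C_c^\infty(\bR^3)$ with disjoint supports. Indeed, otherwise a product of directional derivatives would annihilate $n$, and hence $\varphi$. So the theorem covers every non-magnetic array of separated smooth inclusions. As a consequence, we obtain the irreducibility of the Bloch variety and the absence of embedded eigenvalues for all media satisfying (A) and (B) (see \S\ref{SecApp}). We do not classify the reducible cases among the remaining media, and we do not treat discontinuous or anisotropic coefficients.

The proof runs as follows. We rewrite (\ref{Max}) as a Schr\"odinger system, which confines $F_\omega$ to thin tubes around the translates of the cone $k\cdot k=0$. Far from the real space, each tube is crossed by very many others, and a component could a priori pass from one tube to another. We show that the crossings at which this can happen lie extremely close to a curve (Proposition \ref{thin}), so that almost every path avoids them. A convexity argument gives a point of the component away from all resonances (Lemma \ref{start}). Starting there, we can carry the component to a fixed small disc, which meets $F_\omega$ in at most two points. This proves the first assertion.

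Under (A), the two points belong to an electric and a magnetic sheet, which stay apart outside the resonances. Near the resonance attached to a primitive vector $b\in\Lambda$, the surface approaches the spectral curve of a $2\times2$ Hill operator; the scalar version of this limit is due to \cite{BKT}. The off-diagonal entries of the potential are given by the coefficients $\hat n(jb)$. By (B), we can choose a long vector $b$ for which they open a handle between the two sheets (Lemma \ref{handle}). Hence every component contains both points.

\section{Fermi surfaces}

We fix $\omega\in\bC^\times$ and write $F=F_\omega$. The dot and cross products on $\bC^3$ are bilinear, $\xi^2=\xi\cdot\xi$, and $|\cdot|$ is the Hermitian norm. Put $\nabla_k=\nabla+ik$. Let $\cD$ be the space of pairs $(E,H)\in L^2(\bT)^6$ whose curls are in $L^2$, and define $\cM(k):\cD\to L^2(\bT)^6$ by
\[
\cM(k)(E,H)=(\nabla_k\times E-i\omega\mu H,\ \nabla_k\times H+i\omega\varepsilon E).
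\]

\begin{lem}\label{Fred}
The operator $\cM(k)$ is Fredholm of index zero.
\end{lem}
\begin{proof}
Suppose that $(E_j,H_j)\to0$ weakly in $\cD$ and that the images tend to zero in $L^2$. Then $E_j,H_j\to0$ in the Sobolev space of order $-1$. By the equations and their divergences, the same holds for the curls and divergences of $E_j$ and $H_j$. Fourier series now give $E_j,H_j\to0$ in $L^2$, and hence in $\cD$. Thus $\cM(k)$ has finite-dimensional kernel and closed range, and its index is constant on $\bC^3\times\bC^\times\ni(k,\omega)$. For real $k$ and non-real $\omega$ it is invertible, by the self-adjointness of the Maxwell operator with the weights $\varepsilon,\mu$.
\end{proof}

The next reduction is known from inverse problems \cite{CP,OS}. Put $\alpha=\frac12\log\varepsilon$ and $\beta=\frac12\log\mu$, and define a $6\times6$ matrix function by
\[
Q=\begin{pmatrix}
\Delta\alpha+|\nabla\alpha|^2-2\Hess\alpha & -2i\omega\nabla n\times{}\\
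2i\omega\nabla n\times{} & \Delta\beta+|\nabla\beta|^2-2\Hess\beta
\end{pmatrix}-\omega^2n^2 .
\]

\begin{lem}\label{Schr}
For any distribution solution $(E,H)$ of \textup{(\ref{Max})}, the field $\Psi=(U,V)=(e^\alpha E,e^\beta H)$ satisfies $(-\Delta+Q)\Psi=0$. In particular, it is smooth.
\end{lem}
\begin{proof}
Put $A=\nabla\alpha$ and $B=\nabla\beta$. The system (\ref{Max}) reads
\begin{equation}\label{first}
(\nabla-A)\times U=i\omega nV,\qquad(\nabla-B)\times V=-i\omega nU,
\end{equation}
and it implies $(\nabla+A)\cdot U=0$. Since $A$ is a gradient, expanding the products gives
\begin{multline*}
(\nabla+A)\times((\nabla-A)\times U)-(\nabla-A)((\nabla+A)\cdot U)\\
=(-\Delta+\Delta\alpha+|A|^2-2\Hess\alpha)U.
\end{multline*}
By (\ref{first}) and $n(A+B)=\nabla n$, the left-hand side equals $2i\omega\nabla n\times V+\omega^2n^2U$. The equation for $V$ follows by symmetry.
\end{proof}

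Let $Q_m$ be the Fourier coefficients of $Q$. Then $Q_0=\mathrm{diag}(\lambda_1I_3,\lambda_2I_3)$, where $\lambda_1$ and $\lambda_2$ are the mean values of $|\nabla\alpha|^2-\omega^2n^2$ and $|\nabla\beta|^2-\omega^2n^2$. So (A) means $\lambda_1\neq\lambda_2$. We fix $q\geq2$ which bounds $\sum_m\|Q_m\|$ for all the media $(\varepsilon^a,\mu^a)$ with $0\leq a\leq1$.

Put $f_m(k)=(k+m)^2$. We give sequences $\psi=(\psi_m)_{m\in\Lambda}$ in $\bC^6$ the norm $\|\psi\|=\sup_m|\psi_m|$, and we put
\[
(L(k)\psi)_m=f_m(k)\psi_m+\sum_{m'}Q_{m-m'}\psi_{m'}.
\]
We call $\psi$ a \emph{solution at $k$} if $\|\psi\|=1$ and $\sum_m\psi_me^{i(k+m)\cdot x}$ satisfies (\ref{first}). Then $L(k)\psi=0$, and with $\psi_m=(U_m,V_m)$ we have
\begin{equation}\label{basic}
|f_m(k)||\psi_m|\leq q,\qquad |(k+m)\times U_m|+|(k+m)\times V_m|\leq C
\end{equation}
for a constant $C$ independent of $k$ and $m$. We denote by $F^0$ the set of $\xi\in\bC^3$ at which there is a solution with $|\psi_0|=1$.

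\begin{lem}\label{cover}
The set $F^0$ is closed and contained in $\{|\xi^2|\leq q\}$, and $F$ is the locally finite union of the sets $F^0-m$ for $m\in\Lambda$. Moreover, $F$ is locally the zero set of a non-zero holomorphic function.
\end{lem}
\begin{proof}
A coordinatewise limit of solutions with $|\psi_0|=1$ is again one, so $F^0$ is closed. The inclusion follows from (\ref{basic}) and gives the local finiteness. The coefficients of a solution at $k$ tend to zero, so $|\psi_m|=1$ for some $m$, and then $k+m\in F^0$.

By Lemma \ref{Fred} and analytic Fredholm theory \cite{Kuc93}, it remains to see that $F\neq\bC^3$. Following Thomas \cite{Tho}, take $\gamma\in\Gamma\setminus\{0\}$ and $k=a+it\gamma$ with $a\in\bR^3$ and $a\cdot\gamma=\pi$. Then $|\Im f_m(k)|\geq2\pi t$ for all $m$, so $L(k)$ is injective on bounded sequences for large $t$.
\end{proof}

For $\xi\notin\bR^3$, put $t=|\Im\xi|$ and $e=e(\xi)=t^{-1}\Im\xi$. We will intersect $F$ with the holomorphic discs
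\[
D(\xi,\rho)=\{\xi_s\mid s\in\bC,\ |s|\leq\rho\},\qquad \xi_s=\xi+\frac{s}{2it}\,e.
\]
Suppose that $\xi^2$ and $s$ are bounded and $t$ is large. Then $e(\xi_s)=e$. Let $e'$ be the unit vector along the part of $\Re\xi$ orthogonal to $e$, and put $w(\xi)=e'\times e$. The point $\xi$ is continuously parametrized by $\xi^2$, $t$ and the orthonormal pair $(e',e)$, and $\xi=t(e'+ie)+O(1/t)$. Hence, for $v\in\bR^3$,
\begin{align}
|\xi\cdot v|&=t\,|v\times w(\xi)|+O(|v|/t),\label{angle}\\
(\xi_s+v)^2&=(\xi+v)^2+s+O((1+|v|)/t).\label{shift}
\end{align}
We will also use that $|v\times v'|$ is bounded away from zero for non-parallel $v,v'\in\Lambda$.

\section{Localization and crossings}

From now on $r$ is a large parameter, and we put
\[
R=r^{1/100},\qquad T=r^{1/4},\qquad \cS=\{\xi\in\bC^3\mid r/2\leq|\Im\xi|\leq4r\}.
\]
All statements involving $r$ are meant for sufficiently large $r$. Constants do not depend on $r$, and $O(r^{-\infty})$ means $O(r^{-N})$ for every $N$. The letters $v$ and $m$ denote elements of $\Lambda$. The first two lemmas separate the small diagonal entries of $L(k)$ into clusters, in a manner familiar from the perturbation theory of periodic operators (see for example \cite{Kar}).

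\begin{lem}\label{few}
There exists $C_0$, depending only on $\Lambda$, with the following property. For any fixed $M\geq1$ and any $\xi\in\cS$ with $|\xi^2|\leq M$, at most $C_0\sqrt M$ vectors $v$ satisfy $|v|\leq R$ and $|f_v(\xi)|\leq M$.
\end{lem}
\begin{proof}
Such a vector satisfies $|\xi\cdot v|\leq R^2$, so $|v\times w(\xi)|=O(R^2/r)$ by (\ref{angle}). The cross product of two of them is $O(R^3/r)$, hence zero. Thus they lie in some $\bZ b$ with $b\in\Lambda\setminus\{0\}$. Now $f_{jb}(\xi)$ is a quadratic polynomial in $j$ with leading coefficient $|b|^2$, so $j$ must be within $\sqrt M/|b|$ of one of its roots.
\end{proof}

Let $L_R(\xi)$ be the submatrix of $L(\xi)$ with indices $|v|\leq R$. Its determinant $P(\xi)$ is a polynomial of degree at most $r$, which vanishes identically on no complex line with real direction. For $0<\delta\leq1/2$, put
\[
\sigma(\xi)=\min_{\|\phi\|=1}\|L_R(\xi)\phi\|,\qquad
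\Sigma(\delta)=\{\xi\in\cS\mid|\xi^2|\leq q+\delta,\ \sigma(\xi)\leq\delta\}.
\]

\begin{lem}\label{local}
Fix $N\geq1$ and put $\delta=r^{-N}$. Suppose that $\xi\in\cS$, $|\psi_0|=\|\psi\|=1$ and $\|L(\xi)\psi\|\leq\delta/3$. Then $\xi\in\Sigma(\delta)$. In particular, $F^0\cap\cS\subseteq\Sigma(\delta)$.
\end{lem}
\begin{proof}
The equation at $0$ gives $|\xi^2|\leq q+\delta$. By Lemma \ref{few}, the ball $|v|\leq R$ contains a concentric spherical shell of width $cR$, with a constant $c>0$, on which $|f_v(\xi)|\geq2q$. The $Q_m$ decay faster than any power, so on this shell
\[
|\psi_v|\leq\frac{\delta}{6q}+\frac12\max_{|v'-v|\leq\sqrt R}|\psi_{v'}|+O(r^{-\infty}).
\]
Iterating $\lfloor c\sqrt R/3\rfloor$ times, we get $|\psi_v|\leq\delta/(3q)+O(r^{-\infty})$ on the middle third of the shell. Let $\chi$ be the indicator function of the ball bounded by the middle sphere. Then
\[
(L(\xi)\chi\psi)_v=\chi_v(L(\xi)\psi)_v+\sum_{v'}(\chi_{v'}-\chi_v)Q_{v-v'}\psi_{v'}.
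\]
In each non-zero term of the sum, either $v'$ lies in the middle third or $|v-v'|\geq cR/6$. Hence $\|L(\xi)\chi\psi\|\leq2\delta/3+O(r^{-\infty})\leq\delta$, while $\|\chi\psi\|=1$.
\end{proof}

\begin{lem}\label{Loj}
For any $C\geq1$, there exist $C',\kappa>0$ with the following property. Let $\Pi\subseteq\bC^l$, with $l\leq2$, be a closed polydisc centered at $0$ with radii in $[1,C]$. Let $G$ be a holomorphic map to $\bC^l$, defined and bounded by $C$ on the open polydisc whose radii are larger by one. Suppose that, in the maximum norm, $\|G\|\geq1$ on $\partial\Pi$ and $\|G(0)\|\leq1/2$. Then $G$ has an isolated zero $z$ with $|z|\leq C'\|G(0)\|^\kappa$.
\end{lem}
\begin{proof}
Over the open unit polydisc, $G|_\Pi$ is proper, and therefore a finite branched covering. Its degree is bounded in terms of $C$, by the Cauchy estimates and a comparison of volumes. So we can choose a linear form $\ell$ of norm one with $|\ell(z)|\geq c|z|$ at every zero $z\in\Pi$ of $G$, where $c>0$ depends only on $C$. The function $y\mapsto\prod_{z\in\Pi,\,G(z)=y}\ell(z)$, formed with multiplicities, is holomorphic and bounded, and it vanishes at $G(0)$. Its value at $0$ is thus $O(\|G(0)\|)$, and the lemma follows.
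\end{proof}

We denote by $Y_m$ the union of the one-dimensional components of $\{P(\xi)=P(\xi+m)=0\}$. By B\'ezout's inequality, its degree is at most $r^2$.

\begin{prop}\label{thin}
There exists $\kappa\in(0,1]$ such that the following holds for $\delta=r^{-N}$, with any fixed $N\geq1$, and any $\xi\in\Sigma(\delta)$.
\begin{enumerate}
\item\label{thin1} We have $P(\xi_s)=0$ for some $s=O(\delta^\kappa)$.
\item\label{thin2} If $\xi+m\in\Sigma(\delta)$ and $|m|\geq R^2$, then the distance from $\xi$ to $Y_m$ is $O(\delta^\kappa)$.
\end{enumerate}
\end{prop}
\begin{proof}
Fix $M\geq10q$ with $(2q+4)C_0\sqrt M<M/4$. Let $I$ be the set of $v$ with $|v|\leq R$ and $|f_v(\xi)|\leq M$. By Lemma \ref{few}, there exists $\rho\in[M/4,M/2]$ which differs by at least $q+2$ from all $|f_v(\xi)|$ with $|v|\leq R$. We say that $\xi'$ has \emph{offset} $s$ from $\xi$ if
\[
|f_v(\xi')-f_v(\xi)-s|<1\quad\text{for all }|v|\leq R.
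\]

Suppose that $\xi'$ has an offset with $|s|\leq\rho+1$. Then $|f_v(\xi')|\geq q+1$ for the indices outside $I$, so the corresponding block of $L_R(\xi')$ has an inverse of norm at most one. Its Schur complement $S(\xi')$ is holomorphic, of bounded size and of bounded norm. Thus $g=\det S$ is bounded and has the same zeros as $P$ at such points. If $|s|=\rho$, then $|f_v(\xi')|\geq q+1$ for all $|v|\leq R$. Since $S^{-1}$ is a block of $L_R^{-1}$, we then have $\|S^{-1}\|\leq1$ and $|g(\xi')|\geq1$. Finally, let $\phi$ realize $\sigma(\xi)$ and let $\phi_I$ be its restriction to $I$. The other entries of $\phi$ are bounded by $\delta+q\|\phi_I\|$, so $\|\phi_I\|\geq1/(2q)$. Since $\|S(\xi)\phi_I\|\leq(1+q)\delta$, we obtain $g(\xi)=O(\delta)$.

By (\ref{shift}), the point $\xi_s$ has offset $s$. Lemma \ref{Loj} for $s\mapsto g(\xi_s)$ proves (\ref{thin1}).

For (\ref{thin2}), let $g'$ and $\rho'$ be attached to $\xi+m$ in the same way. For bounded $s,s'$, put
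\[
\xi'=\xi+\frac{s+s'}{4it}\,e+\frac{s'-s}{2|m|^2}\,m.
\]
Both $\xi\cdot e$ and $(\xi+m)\cdot e$ are $it+O(1/r)$. Also $2\xi\cdot m=-|m|^2+O(1)$ and $\xi'-\xi=O(R^{-2})$. Hence, uniformly for $|v|\leq R$,
\[
f_v(\xi')=f_v(\xi)+s+o(1),\qquad f_v(\xi'+m)=f_v(\xi+m)+s'+o(1).
\]
In particular $(s,s')$ are coordinates on a complex plane through $\xi$, and Lemma \ref{Loj} applies to $(g(\xi'),g'(\xi'+m))$ on $|s|\leq\rho$, $|s'|\leq\rho'$. It gives a common zero of $P$ and $P(\cdot+m)$ within $O(\delta^\kappa)$ of $\xi$ which is isolated in this plane. Such a zero lies on $Y_m$.
\end{proof}

\begin{cor}\label{circle}
Put $\delta_0=r^{-10/\kappa}$. For any $k$ with $r\leq|\Im k|\leq3r$, there exists $\rho\in[r^{-5},2r^{-5}]$ such that $\partial D(k,\rho)$ meets none of the sets $\Sigma(\delta_0)-m$.
\end{cor}
\begin{proof}
Only $O(r^3)$ of these sets meet $D(k,1)$. By Proposition \ref{thin} (\ref{thin1}), each of the intersections is covered by $r$ discs of radius $O(r^{-10})$ in the coordinate $s$. The excluded radii therefore have measure $O(r^{-6})$.
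\end{proof}

\section{Occupied discs}

Let $Z$ be the inverse image in $\bC^3$ of an irreducible component of $F/\Lambda$. It is a $\Lambda$-periodic hypersurface. Put
\[
F^\natural=\bigcup_{|v|\leq R^2}(F^0-v).
\]

\begin{dfn}
Let $r\leq|\Im\xi|\leq3r$ and $0<\rho\leq1$. We say $D(\xi,\rho)$ is \emph{admissible} if
\begin{enumerate}
\item its boundary has distance greater than $r^{-2}$ from $F^\natural$, and
\item it has distance greater than $r^{-2}$ from $F^0-v$ for $R^2<|v|\leq2R^2$.
\end{enumerate}
We denote by $p(\xi,\rho)$ the proportion, in Lebesgue measure, of the points $\xi'$ with $|\xi'-\xi|<r^{-3}$ for which
\begin{equation}\label{hit}
D(\xi',\rho)\cap Z\cap F^\natural\neq\emptyset.
\end{equation}
An admissible disc is said to be \emph{occupied} if $p(\xi,\rho)>1/2$.
\end{dfn}

\begin{prop}\label{propag}
Uniformly for admissible discs, we have $p(1-p)=O(r^{-\infty})$. In a continuous path of admissible discs, either all or none are occupied.
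\end{prop}
\begin{proof}
Put $\tau=r^{-N}$ with any fixed $N\geq1$. Let $W$ be the set of points of $F^\natural$ within distance one of $\xi$ which also lie in $F^0-m$ for some $|m|>2R^2$. By Lemma \ref{local} and Proposition \ref{thin} (\ref{thin2}), it lies within $\tau$ of a union of $O(R^6r^3)$ curves $Y_{m-v}-v$. This union has degree at most $r^6$. A curve of degree $d$ has area between $\pi a^2$ and $d\pi a^2$ in a ball of radius $a$ centered on it \cite{Chi}. Hence $W$ is covered by $O(r^6\tau^{-2})$ balls of radius $\tau$.

Let $\Theta$ be the set of $\xi'$ with $|\xi'-\xi|<r^{-3}$ such that $D(\xi',\rho)$ meets $W$. If this disc contains $z$, then $\xi'=z+a\,e(z)$ with $a\in\bC$ and $|a|\leq1$. So $\Theta$ is covered by $O(r^6\tau^{-4})$ balls of radius $\tau$.

The condition (\ref{hit}) is closed in $\xi'$. We claim that it is open at any $\xi'\notin\Theta$ in the ball. By admissibility and Lemma \ref{cover}, the sets $F$ and $F^\natural$ agree near each point of $D(\xi',\rho)\cap F^\natural$. Thus the set in (\ref{hit}) is a compact analytic subset of the open disc, and so it is finite. An isolated intersection of a hypersurface with a holomorphic disc persists when the disc is moved slightly, and the nearby points of $Z$ lie in $F^\natural$. This proves the claim.

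It follows that a segment in the ball which joins a point satisfying (\ref{hit}) to a point violating it must meet $\Theta$. In a ball of radius at most one in $\bR^6$, the pairs of points whose segment meets a given ball of radius $\tau$ have measure $O(\tau^5)$. Hence $p(1-p)r^{-36}=O(r^6\tau)$, which is the first assertion.

If the centers and radii of two admissible discs differ by at most $r^{-4}$, then the two balls coincide up to a proportion $o(1)$. On their intersection, (\ref{hit}) is the same condition for both radii, by admissibility. Together with the first assertion, this gives the second.
\end{proof}

Put $\theta=\min\{1,|\lambda_1-\lambda_2|/4\}$ if $\lambda_1\neq\lambda_2$, and $\theta=1$ otherwise. Put $K=10q^2/\theta$.

\begin{dfn}
Let $r\leq|\Im\xi|\leq3r$.
\begin{enumerate}
\item We say $\xi$ is \emph{non-resonant} if $|f_v(\xi)|\geq K+2$ for $0<|v|\leq3R^2$.
\item We say $\xi$ is \emph{generic} if $|\xi\cdot v|\geq T|v|$ for $0<|v|\leq3R^2$.
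\item For $j=1,2$, a \emph{standard disc of type $j$} is a disc $D(\xi,\theta)$ such that $\xi$ is non-resonant and $|\xi^2+\lambda_j|\leq\theta/2$.
\end{enumerate}
\end{dfn}

Since $R^2=o(T)$, a generic point with bounded $\xi^2$ is non-resonant. This remains true if $T$ is replaced by $T/5$.

Suppose that $\xi'\in F^0$ satisfies $|f_v(\xi')|\geq K$ for $0<|v|\leq3R^2$. By (\ref{basic}), the equation at $0$ gives $|(\xi'^2+Q_0)\psi_0|\leq q^2/K+o(1)$. Thus
\begin{equation}\label{label}
\min_{j=1,2}|\xi'^2+\lambda_j|\leq\theta/10+o(1).
\end{equation}

\begin{lem}\label{standard}
Standard discs are admissible. Any two standard discs of type $j$ with generic centers are joined by a path of standard discs of type $j$.
\end{lem}
\begin{proof}
By (\ref{shift}), within $r^{-2}$ of a standard disc we have $|f_v|\geq K>q$ for $0<|v|\leq3R^2$. So the sets $F^0-v$ with such $v$ do not come this close. Within $r^{-2}$ of the boundary, $|\xi'^2+\lambda_j|$ lies between $\theta/2-o(1)$ and $3\theta/2+o(1)$. By (\ref{label}) and the choice of $\theta$, no such point is in $F^0$.

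By (\ref{angle}), a generic center satisfies $|v\times w(\xi)|\geq T|v|/(4r)$ for $0<|v|\leq3R^2$, and these inequalities imply non-resonance. They remove from the unit sphere finitely many caps of radius $O(T/r)$, whose centers are at least $cR^{-4}$ apart for a constant $c>0$. The rest of the sphere is path-connected. The parametrization by $\xi^2$, $t$ and $(e',e)$ now gives the required path.
\end{proof}

We say that \emph{type $j$ is occupied} if the standard discs of type $j$ with generic centers are occupied. By Proposition \ref{propag} and Lemma \ref{standard}, it is enough that one of them is.

\begin{lem}\label{start}
There exists $k\in Z$ with $3r/2\leq|\Im k|\leq5r/2$ such that $k+m$ is generic whenever $|f_m(k)|\leq q+1$.
\end{lem}
\begin{proof}
The set $\cA=\Im Z\subseteq\bR^3$ is closed, by periodicity. The connected components of its complement are convex, by Bochner's tube theorem \cite[Theorem 2.5.10]{Hor} applied to the reciprocal of an entire function defining $Z$.

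Suppose that the lemma fails. Then every $y\in\cA$ with $3r/2\leq|y|\leq5r/2$ is within $T$ of one of the planes $v^\perp$ with $0<|v|\leq3R^2$. There are $O(R^6)$ such planes, and they meet at angles at least $cR^{-4}$. So the points of the sphere $|y|=2r$ within $10T$ of two different planes are covered by $O(R^{12})$ caps of radius $O(TR^4)$. Since $R^{16}T=o(r)$, a suitable rotation $\cL$ of the union of the three coordinate great circles avoids these caps. The set $\cL$ is connected, and its convex hull contains the ball $|y|\leq r$. This ball meets $\cA$ for large $r$. Hence there exists $y_0\in\cL\cap\cA$.

The point $y_0$ is within $T$ of $b^\perp$ for a primitive $b\in\Lambda$ with $|b|\leq3R^2$, and farther than $10T$ from all the other planes. Put $\hat b=b/|b|$ and write $k=k'+u\hat b$ with $k'\cdot b=0$; a prime will denote this projection for other vectors too. Consider the region
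\[
|\Im k'-y_0'|<1,\qquad|\Im u|<2T.
\]
Every point of $Z$ in it has a translate $\xi=k+m$ with $|\xi^2|\leq q+1$ which is not generic. Only multiples of $b$ can be responsible for this, so $|\xi\cdot\hat b|<T$. In particular $|\Im u|<T$. Thus this part of $Z$, taken modulo $\bZ b$, is proper over the tube $|\Im k'-y_0'|<1$. Its fibers are compact analytic subsets of an annulus, hence finite. It is non-empty of dimension two, so it surjects onto the tube.

Therefore, for every real $a\in b^\perp$, there exists $m$ with
\[
|a+m'+\hat b\times y_0'|\,|a+m'-\hat b\times y_0'|=|(a+m'+iy_0')^2|\leq2T^2.
\]
Since $|y_0'|\geq r$, two discs of radius $2T^2/r=2r^{-1/2}$ cover the quotient of $b^\perp$ by the projection of $\Lambda$. This torus has area $\mathrm{vol}(\bR^3/\Lambda)/|b|\geq cR^{-2}$, which is a contradiction.
\end{proof}

\begin{prop}\label{one}
At least one of the two types is occupied.
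\end{prop}
\begin{proof}
Take $k$ as in Lemma \ref{start} and $\rho$ as in Corollary \ref{circle}. Near $\Sigma(\delta_0)$, the functions $\xi^2$ and $\sigma(\xi)$ have Lipschitz constant $O(r)$. So, for $|k'-k|<\delta_0r^{-2}$, the circle $\partial D(k',\rho)$ misses all the sets $\Sigma(\delta_0/2)-m$. By Lemma \ref{local} it misses $F$, and by the argument principle $D(k',\rho)$ meets $Z$.

Only $O(r^3)$ of the sets $F^0-m$ meet these discs. Hence there exists $m$ such that $D(k',\rho)$ meets $Z\cap(F^0-m)$ for a set of $k'$ of measure at least $cr^{-3}(\delta_0r^{-2})^6$. The point $\xi=k+m$ is within $r^{-5}$ of $F^0$, so it is generic by the choice of $k$. By (\ref{label}), the disc $D(\xi,\theta)$ is standard of some type. Since $Z$ is periodic, $p(\xi,\theta)$ is at least a fixed negative power of $r$. By Proposition \ref{propag}, this disc is occupied.
\end{proof}

\section{Electric and magnetic sheets}

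In this section we assume (A) and (B). Let $b\in\Lambda$ be primitive and put $\hat b=b/|b|$. Choose an orthonormal pair $e_1,e_2$ with $e_1\times e_2=\hat b$ and put $\nu=e_1+ie_2$. Then $b\cdot\nu=0$ and $\hat b\times\nu=-i\nu$. It follows that, for $j\in\bZ$, the matrix $Q_{jb}$ preserves $\bC\nu\oplus\bC\nu$ and acts on it by a matrix of the form
\[
A_j=\begin{pmatrix}*&-c_j\\ c_j&*\end{pmatrix},\qquad c_j=2i\omega j|b|\,\hat n(jb).
\]
We have $A_0=\mathrm{diag}(\lambda_1,\lambda_2)$ and $|c_{-j}|=|c_j|$. Let $\cC$ be the set of $(u,z)\in\bC^2$ for which the Hill equation
\begin{equation}\label{Hill}
(z+2j|b|u+j^2|b|^2)\phi_j+\sum_{l\in\bZ}A_{j-l}\phi_l=0\qquad(j\in\bZ)
\end{equation}
has a non-zero bounded solution with values in $\bC^2$.

If $b$ is fixed, $\xi\in\cS$, $\xi^2$ is bounded and $|\xi\cdot\hat b|\leq3T$, then (\ref{angle}) gives $|\hat b\times w(\xi)|=O(T/r)$. Applying (\ref{angle}) again, we find a constant $c>0$ with
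\begin{equation}\label{off}
|\xi\cdot v|\geq cr\quad\text{and}\quad|f_v(\xi)|\geq cr\qquad(v\notin\bZ b,\ |v|\leq3R^2).
\end{equation}

\begin{lem}\label{limit}
Fix $b$. Suppose that, along a sequence $r\to\infty$, we are given $\xi\in\cS\cap(F^0-v)$ with $|v|\leq3R^2$ such that $\xi/|\Im\xi|\to\nu$ and $(\xi\cdot\hat b,\xi^2)\to(u,z)$. Then $v$ is eventually a bounded multiple of $b$, and $(u,z)\in\cC$.
\end{lem}
\begin{proof}
The first assertion follows from $|f_v(\xi)|\leq q$ and (\ref{off}). So we may assume that $v$ is constant. Take solutions $\psi$ at $\xi$ with $|\psi_v|=1$, and pass to a coordinatewise convergent subsequence. By (\ref{off}) and the first inequality of (\ref{basic}), the limit is supported on $\bZ b$. By the second, it takes values in $\bC\nu\oplus\bC\nu$. By dominated convergence, it solves (\ref{Hill}).
\end{proof}

For $m=Jb$ with $J\geq1$, we will use the functions
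\[
h=2|m|u+|m|^2,\qquad z'=z+h.
\]
Thus $z$ and $z'$ correspond to $\xi^2$ and $(\xi+m)^2$. They are coordinates on $\bC^2$, and
\begin{equation}\label{diag}
z+2j|b|u+j^2|b|^2=z+jh/J+j(j-J)|b|^2.
\end{equation}

\begin{lem}\label{handle}
There exist a primitive $b$ with $|b|^2\geq2K$, a multiple $m=Jb$ with $J\geq1$, and a path in $\cC$ with the following properties.
\begin{enumerate}
\item\label{h1} Near each point of the path, $\cC$ is the graph of a holomorphic function of $u$.
\item\label{h2} We have $|z+\lambda_1|\leq\theta/2$ at the initial point, $|z'+\lambda_2|\leq\theta/2$ at the terminal point, and $h=2iK$ at both.
\item\label{h3} At either endpoint, $(u,z+s)\notin\cC$ for $0<|s|\leq\theta$.
\end{enumerate}
\end{lem}
\begin{proof}
By (B) and $\omega\neq0$, we can let $|b|\to\infty$ through primitive vectors for which some $c_j$ is non-zero. Then $\eta=\sum_{j\neq0}\|A_j\|$ tends to zero. For each such $b$, choose $J\geq1$ with $|c_J|=\max_j|c_j|>0$. In this proof, implied constants are independent of $b$.

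We work on the bidisc $|z|,|z'|\leq4K$, and index the unknowns in (\ref{Hill}) by $\bZ\times\{1,2\}$. The off-diagonal part of the system has norm $O(\eta)$. By (\ref{diag}), the diagonal entries with $j\neq0,J$ tend to infinity uniformly. The other four are
\[
X=z+\lambda_1,\qquad z+\lambda_2,\qquad z'+\lambda_1,\qquad Y=z'+\lambda_2.
\]

First consider the set where $|X|\leq2\theta$ and $|z'+\lambda_1|,|z'+\lambda_2|\geq\theta/2$. A Neumann series eliminates all unknowns but the one with index $(0,1)$, and leaves a holomorphic equation $X+O(\eta)=0$. By Rouch\'e's theorem, $\cC$ is here a single graph $\cC_1$, on which $X=O(\eta)$, over a connected domain in the $z'$-plane. Similarly we obtain a connected graph $\cC_2$, on which $Y=O(\eta)$. If we fix $h=2iK$ instead, the same equations have exactly one solution with $|X|\leq2\theta$ and exactly one with $|Y|\leq2\theta$. This gives points of $\cC_1$ and $\cC_2$ satisfying (\ref{h1}), (\ref{h2}) and (\ref{h3}).

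Next consider the set $|X|,|Y|\leq2\theta$. Here we can eliminate all unknowns but those with indices $(0,1)$ and $(J,2)$. The resulting holomorphic matrix is
\[
\begin{pmatrix}
X+O(\eta)&-c_{-J}+O(\eta|c_J|)\\
c_J+O(\eta|c_J|)&Y+O(\eta)
\end{pmatrix}.
\]
To see the off-diagonal estimates, expand the term of order $l\geq2$ in the Neumann series as a sum over paths of $l$ steps between the two indices. Some step changes the second component of the index, and so contributes a factor $\pm c_j$. This step is determined by its position and by the other $l-1$ steps. Bounding its factor by $|c_J|$ and summing over the others, we see that the term is at most $l|c_J|(C\eta/\theta)^{l-1}$.

Thus $\cC$ is given here by $X'Y'=-c_Jc_{-J}$, where $X'=X+O(\eta)$ and $Y'=Y+O(\eta)$ are holomorphic coordinates on a slightly smaller bidisc. The constant $c_Jc_{-J}$ is small and non-zero. Hence the part of $\cC$ with $|X'|,|Y'|\leq\theta$ is a smooth annulus, one end of which lies on $\cC_1$ and the other on $\cC_2$. So our two points lie on a connected smooth curve which is open in $\cC$. We join them by a path which avoids the discrete set of critical points of $u$.
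\end{proof}

\begin{prop}\label{both}
Under \textup{(A)} and \textup{(B)}, both types are occupied.
\end{prop}
\begin{proof}
Fix $b$, $m$ and the path of Lemma \ref{handle}; they do not depend on $r$. Put
\[
\xi(u,z)=2r\nu+\frac{z-u^2}{8r}\,\bar\nu+u\hat b.
\]
This point has square $z$, and its product with $\hat b$ is $u$. By compactness, there exists $\rho_0\in(0,\theta]$ such that $(u,z+s)\notin\cC$ for $(u,z)$ on the path and $0<|s|\leq\rho_0$.

Consider the discs $D(\xi(u,z),\rho)$, where either $(u,z)$ is on the path and $\rho=\rho_0$, or it is an endpoint and $\rho_0\leq\rho\leq\theta$. Within $r^{-2}$ of $\xi(u,z)_s$, the pair $(\xi\cdot\hat b,\xi^2)$ equals $(u,z+s)+o(1)$. Hence all these discs are admissible for large $r$, since a sequence of exceptions would contradict Lemma \ref{limit}. Write $(u_1,z_1)$ and $(u_2,z_2)$ for the endpoints, and put $D_j=D(\xi(u_j,z_j),\theta)$. By Proposition \ref{propag}, $D_1$ is occupied if and only if $D_2$ is.

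Starting from $(u_1,z_1)$, we increase $\Im u$ to $2T$, keeping $\Re u$ and $z$ fixed. Then $h$ stays purely imaginary with $|h|\geq2K$. By (\ref{diag}) and $|b|^2\geq2K$, we have
\[
|f_{jb}(\xi(u,z_1))|\geq2K-q-1\geq K+2\qquad(j\neq0).
\]
Together with (\ref{off}), this shows that $\xi(u,z_1)$ stays non-resonant, and that it is generic when $\Im u=2T$. Thus $D_1$ is occupied if and only if type $1$ is.

The disc $D_2+m$ has center $\xi(u_2+|m|,z_2')$, where $z_2'=z_2+2iK$. The same argument, with $-J$ in place of $J$, shows that $D_2+m$ is a standard disc of type $2$, which is occupied if and only if type $2$ is. Near $D_2+m$, the set $F^\natural$ agrees with $F^0$. Near $D_2$, it agrees with $F^0-m$. Since $Z$ is periodic, the two discs have the same value of $p$.

Therefore type $1$ is occupied if and only if type $2$ is, and Proposition \ref{one} completes the proof.
\end{proof}

\section{Proof of the main theorem}

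It remains to find a disc on which the points of $F$ can be counted. We drop the assumptions (A) and (B).

\begin{lem}\label{clean}
There exists $\zeta$, depending only on $\Lambda$, $q$ and $r$, with $\zeta^2=0$ and the following properties.
\begin{enumerate}
\item\label{c1} Every point within $r^{-2}$ of $D(\zeta,2q)$ is generic and satisfies $|f_m|>q$ for all $m\neq0$.
\item\label{c2} For $|\xi-\zeta|<r^{-3}$, the disc $D(\xi,2q)$ meets $F$ in one or two points, none of which is on its boundary.
\end{enumerate}
\end{lem}
\begin{proof}
Choose $a\in\bR^3$ uniformly in the shell $3r/2\leq|a|\leq5r/2$, choose $e$ uniformly on the unit circle of $a^\perp$, and put $\zeta=a+i|a|e$. For $m\neq0$, we have
\[
f_m(\zeta)=2a\cdot m+|m|^2+2i|a|\,e\cdot m.
\]
If $|f_m(\zeta)|\leq4q$, then $|m|\leq6r$ and $a$ lies in a slab of width $O(1/|m|)$ orthogonal to $m$. For given $a$, the imaginary part is bounded by $4q$ with probability $O(1/|a\times m|)$. Integrating over the slab, we see that $|f_m(\zeta)|\leq4q$ has probability $O(r^{-2}|m|^{-2})$. The sum over $m$ is $O(1/r)$. Moreover, $w(\zeta)$ is uniformly distributed on the sphere. By (\ref{angle}), the probability that $|\zeta\cdot v|<2T|v|$ for some $0<|v|\leq3R^2$ is $O(R^6T^2/r^2)$.

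Take $\zeta$ outside all these events. Let $\xi$ be within $r^{-2}$ of $D(\zeta,2q)$. Then $\xi$ is generic. If $|f_m(\xi)|\leq q$, then (\ref{shift}) applied at $\xi+m$ gives $|f_m(\zeta)|\leq3q+o(1)$, so $m=0$. This proves (\ref{c1}).

Now let $|\xi-\zeta|<r^{-3}$. On $\partial D(\xi,2q)$ we have $|f_m|>q$ for every $m$, including $m=0$. By the choice of $q$, the operators $\cM$ of all the media $(\varepsilon^a,\mu^a)$ with $0\leq a\leq1$ are invertible on this circle. By Lemma \ref{Fred} and the operator Rouch\'e theorem \cite{GS}, the total multiplicity of the points of the disc where $\cM$ is not invertible is the same for all these media. For $\varepsilon=\mu=1$, the operator is a direct sum of $6\times6$ matrices with determinants $-\omega^2(f_m-\omega^2)^2$. Since $|\omega|^2\leq q$, only the one with $m=0$ degenerates on the disc, and the total multiplicity is two.
\end{proof}

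Let $Z_1,\ldots,Z_l$ be the inverse images of finitely many distinct components of $F/\Lambda$. Take $r$ so large that the results above apply to each of them, and let $\zeta$ be as in Lemma \ref{clean}. The interior of $D(\zeta,2q)$ contains the discs $D_j=D(\zeta_{-\lambda_j},\theta)$ for $j=1,2$. They are standard of type $j$ with generic centers, and they are disjoint under (A).

By admissibility and Lemma \ref{clean} (\ref{c1}), the circle $\partial D_j$ has distance greater than $r^{-2}$ from the whole of $F$. So if $D_j$ is occupied for $Z_i$, the argument principle shows that $Z_i$ meets $D_j$ itself. These intersections are isolated, and they persist when the disc is moved slightly. By Proposition \ref{one}, each $Z_i$ therefore meets $D(\xi,2q)$ for all $\xi$ close to $\zeta$. Under (A) and (B), it does so in at least two points, by Proposition \ref{both}.

The pairwise intersections of the $Z_i$ have complex dimension at most one. Thus $D(\xi,2q)$ avoids them for almost every $\xi$. Now Lemma \ref{clean} (\ref{c2}) gives $l\leq2$ in general, and $2l\leq2$ under (A) and (B). It also shows that $F$ is non-empty, so Theorem \ref{main} follows. \qed

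\begin{rmk}\label{layered}
Condition (B) cannot simply be omitted. Let $\Gamma=\bZ^3$ and $\mu=1$, and let $\varepsilon$ be a non-constant function of $x_3$, so that (A) holds. Setting $E$ or $H$ equal to $(\partial_2\phi,-\partial_1\phi,0)$, we see that $F$ contains the Fermi surfaces of the equations
\[
\Delta\phi+\omega^2\varepsilon\phi=0,\qquad\nabla\cdot(\varepsilon^{-1}\nabla\phi)+\omega^2\phi=0.
\]
These are equivalent to scalar Schr\"odinger equations whose potentials have mean values $\lambda_2$ and $\lambda_1$. By the proofs of Lemma \ref{clean} and (\ref{label}), with $q$ enlarged if necessary, each of the two surfaces meets $D(\zeta,2q)$ in a single point, the first in $D_2$ and the second in $D_1$. Hence $F/\Lambda$ has two components.
\end{rmk}

\section{Applications}\label{SecApp}

Throughout this section, we assume (A) and (B). The Bloch variety is the hypersurface $\{(k,\omega)\mid k\in F_\omega\}$ in $\bC^3\times\bC^\times$.

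\begin{cor}
The Bloch variety is irreducible modulo $\Lambda$.
\end{cor}
\begin{proof}
Let $B_1$ and $B_2$ be the inverse images of two components. By Theorem \ref{main}, the fiber of $B_i$ over any $\omega$ is either empty or equal to $F_\omega$. Take a relatively compact domain $\Omega\subseteq\bC^\times$ over which both $B_i$ are non-empty. We can choose the same $q$, and hence the same $\zeta$ in Lemma \ref{clean}, for all $\omega\in\Omega$. The intersection number of $B_i$ with $D(\zeta,2q)\times\{\omega\}$ is then constant on $\Omega$, and it is positive somewhere. So $B_1$ and $B_2$ agree over $\Omega$, and thus everywhere.
\end{proof}

For $k\in\bR^3\setminus\Lambda$, let $\omega_1(k)\leq\omega_2(k)\leq\cdots$ be the positive Bloch frequencies. They are continuous in $k$, and the closures of their ranges are the spectral bands. The following proof adapts the argument of \cite{KV}.

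\begin{cor}
Let $\tilde\varepsilon$ and $\tilde\mu$ be smooth positive functions on $\bR^3$ which agree with $\varepsilon$ and $\mu$ outside a compact set. If $\omega>0$ is an interior point of a spectral band, then the Maxwell system for $(\tilde\varepsilon,\tilde\mu)$ has no non-zero solution in $L^2(\bR^3)^6$ at the frequency $\omega$.
\end{cor}
\begin{proof}
Some $\omega_j$ takes values on both sides of $\omega$. Thus the real analytic set $F\cap\bR^3$ separates $\bR^3\setminus\Lambda$, and it contains a smooth real surface $S$.

Let $\Phi=(E,H)$ be an $L^2$ solution for $(\tilde\varepsilon,\tilde\mu)$. The proof of Lemma \ref{Schr} does not use periodicity, so $\Phi$ is smooth. It satisfies the periodic system (\ref{Max}) with a source term $g\in C_c^\infty(\bR^3)^6$. Its Floquet transform
\[
\hat\Phi(k)(x)=\sum_{\gamma\in\Gamma}\Phi(x+\gamma)e^{-ik\cdot(x+\gamma)}
\]
is a locally square-integrable function of $k\in\bR^3$ with values in $L^2(\bT)^6$. Almost everywhere it equals $\cM(k)^{-1}\hat g(k)$, which is meromorphic on $\bC^3$.

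The polar set is a periodic union of components of $F$. By Theorem \ref{main}, it is empty or all of $F$. In the latter case, take a point of $S$ at which $F$ is smooth and the leading polar coefficient does not vanish. This is possible, since the real points of a complex curve have dimension at most one. Near this point we have $\|\hat\Phi(k)\|\geq c/\mathrm{dist}(k,S)$, which contradicts square-integrability. Hence $\hat\Phi$ is entire.

Put $\Psi=(e^\alpha E,e^\beta H)$, with the periodic $\alpha$ and $\beta$. Then $(-\Delta+Q)\Psi$ is smooth with compact support. Let $\psi(k)$ be the sequence of Fourier coefficients of $\hat\Psi(k)$. It is entire, its norm is $\Lambda$-periodic, and $\|L(k)\psi(k)\|\leq Ce^{C|\Im k|}$ for a constant $C$. Suppose that $r=|\Im k|$ is large. At every point $k'$ of the circle given by Corollary \ref{circle}, Lemma \ref{local} yields
\[
\|\psi(k')\|\leq3\delta_0^{-1}\|L(k')\psi(k')\|.
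\]
By the maximum principle, after enlarging $C$ we have $|\psi_0(k)|\leq Ce^{C|\Im k|}$ on $\bC^3$. Up to a constant factor, $\psi_0$ is the Fourier transform of $\Psi$. So $\Phi$ has compact support, by the Paley-Wiener-Schwartz theorem.

Lemma \ref{Schr} for $(\tilde\varepsilon,\tilde\mu)$ now turns $\Phi$ into a compactly supported solution $\tilde\Psi$ of a Schr\"odinger system with smooth potential. By changing the potential away from the support, we may assume that it is periodic under a lattice $\Gamma'$ so sparse that the translates of the support are disjoint. If $\tilde\Psi\neq0$, then $\sum_{\gamma\in\Gamma'}e^{ik\cdot\gamma}\tilde\Psi(x-\gamma)$ is a non-zero Bloch solution for every $k\in\bC^3$. This contradicts the last step of the proof of Lemma \ref{cover}. Hence $\Phi=0$.
\end{proof}

\end{document}
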